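\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\E{\mathcal E}\def\OO{\mathcal O}\def\DD{\mathcal D}\def\eps{\varepsilon}
\def\db{\bar\partial}\def\Db{\overline D}
\newcommand{\ov}{\overline}\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Nonlinear stability of the Abrikosov lattice]{Nonlinear stability of the Abrikosov lattice for the Lowest Landau Level equation}
\author{Claude}
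\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hexagonal lattice is a nonlinearly stable solution of the Lowest Landau Level equation for all times, in the whole plane and on strips, modulo a phase and a translation which vary in space. Nearby lattices are stable as well. Using the recent Fourier certificate for the hexagonal lattice, we remove the smallness assumption on the perturbation in the plane and on the narrowest strip. We also show that every bounded datum gives a global solution, and that stability fails if the phase and the translation are required to be constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The equation}
This paper deals with the equation
\begin{equation}\label{LLL}\tag{LLL}
i\partial_tu=\Pi(|u|^2u),\qquad u(0)=u_0,
\end{equation}
where $\Pi$ has the kernel $K(z,w)=\pi^{-1}\exp(z\ov w-|z|^2/2-|w|^2/2)$ with respect to Lebesgue measure on $\C$. The unknown belongs to the lowest Landau level: $u=F(z)e^{-|z|^2/2}$ with $F$ entire. We write $\E^p$ for the space of such functions which lie in $L^p$.

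\subsection{Physical background}
Equation \eqref{LLL} models a Bose--Einstein condensate in fast rotation. The zeros of $u$ are vortices, and they are observed to form a hexagonal array, the Abrikosov lattice. This crystal is very soft. Its oscillations (Tkachenko waves) have a frequency which is quadratic in the wave number $k$, see \cite{MS}, and the Hessian of the energy degenerates like $|k|^4$. On an unbounded domain, the energy therefore does not control the difference between a solution and the lattice.

\subsection{Mathematical results}
Lattice solutions were studied in \cite{ABN}. The equation is known to be locally well-posed in every $\E^p$, and globally if $2\le p\le4$, see \cite{GGT}.

Our starting point is the work of Germain, Schwinte and Thomann \cite{GST}. Their main theorem concerns the \emph{linearized} equation on a \emph{strip}: the hexagonal lattice is stable, and suitable perturbations decay like $t^{-1/3}$. They also show that rectangular lattices are linearly unstable. They leave open nonlinear stability on the strip, stability in the plane, and global existence for bounded data, and they suggest that no other lattice is stable. For the dissipative Ginzburg--Landau flow, Sigal and Tzaneteas \cite{ST} gave a stability criterion involving the function $a-|b|$ defined below, whose sign they computed numerically.

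The static problem has advanced in 2026. From the Fourier certificate of \cite{OAI}, Di Fratta and Slastikov \cite{DS0} and Cheng \cite{Cheng} deduced that the hexagonal lattice minimizes the energy. Cheng also classified the minimizers on tori and proved coercivity of the energy on each fixed torus, with a constant which degenerates as the torus grows; the Hessian on tori goes back to Nier \cite{Nier}. In a harmonic trap, states whose excess energy is small compared with that of one cell form a single crystal \cite{DS1}, and the deformation of the ground state is computed in \cite{DS2}. We know of no earlier nonlinear stability theorem for lattice solutions of \eqref{LLL} on an unbounded domain.

\subsection{Lattice solutions and the distance to them}
Let $\omega(z,w)=\Im(\ov zw)$, and let $R_\alpha u(z)=e^{i\omega(z,\alpha)}u(z+\alpha)$ denote the magnetic translations. Let $\Lambda\subset\C$ be a lattice of covolume $\pi$, and $\langle\cdot\rangle$ the average over a cell. There is a Theta function $\Psi\in\E^\infty$ whose zeros are the points of $\Lambda$, all simple, and which satisfies (see \cite{ABN,GST})
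$$R_\ell\Psi=\varsigma_\ell\Psi\quad(\ell\in\Lambda,\ \varsigma_\ell=\pm1),\qquad\langle|\Psi|^2\rangle=1,\qquad\Pi(|\Psi|^2\Psi)=\beta\Psi,$$
where $\beta=\langle|\Psi|^4\rangle=\sum_{\ell\in\Lambda}e^{-|\ell|^2}$. Thus $e^{-i\beta t}\Psi$ solves \eqref{LLL}. The hexagonal lattice is $\Lambda=\gamma\Z[j]$, with $j=e^{2i\pi/3}$ and $\gamma^2=2\pi/\sqrt3$.

The domain $X$ is either the plane $\C$ or a strip $\C/\ell_0\Z$ with $\ell_0\in\Lambda\setminus\{0\}$. On a strip, wave functions satisfy $R_{\ell_0}u=\varsigma_{\ell_0}u$, and $\E^p(X)$ is defined accordingly. Up to a magnetic translation, the hexagonal setting of \cite{GST} is the case $\ell_0=\gamma$.

Let $\OO=\{e^{i\theta}R_\alpha\Psi:\theta\in\R,\ \alpha\in\C\}$. We measure the distance to $\OO$ on each disc, and then sum over all discs:
$$\delta_r(u;z)=\min_{U\in\OO}\|u-U\|_{L^2(B(z,r))},\qquad\delta=\delta_1,\qquad\DD(u)=\|\delta(u;\cdot)\|_{L^2(X)}.$$
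Note that $\DD(u)\le\sqrt\pi\|u-\Psi\|_{L^2(X)}$. The quantity $\DD$ is a total, not an average, and the orientation of the lattice is fixed in it. If $\DD(u)$ is small, the vortices of $u$ form a crystal without any defect, see Remark \ref{rk-zeros}.

The linearization of \eqref{LLL} around $\Psi$ is described by the functions
\begin{equation}\label{ab}
a(k)=2\sum_{\ell\in\Lambda}e^{-|k+\ell|^2}-\beta,\qquad b(k)=e^{-|k|^2}\sum_{\ell\in\Lambda}e^{-|\ell|^2-2k\ov\ell},\qquad k\in\C.
\end{equation}
We shall use the condition
\begin{equation}\label{S}\tag{S}
a(k)-|b(k)|\ge c\dist(k,\Lambda)^4\quad\text{for some $c>0$ and all $k\in\C$.}
\end{equation}

\subsection{Results obtained}
In \textit{Section \ref{sec2}}, we solve the Cauchy problem for bounded data. This includes bounded data on strips.

\begin{theorem}[Global existence]\label{thm-gwp}
For every $u_0\in\E^\infty$, equation \eqref{LLL} has a unique solution $u\in C^1(\R;\E^\infty)$, and $\|u(t)\|_{L^\infty}\le C\|u_0\|_{L^\infty}\exp(C|t|\,\|u_0\|_{L^\infty}^2)$.
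\end{theorem}

In \textit{Sections \ref{sec3} and \ref{sec4}}, we treat small perturbations of an arbitrary lattice.

\begin{theorem}[Nonlinear stability and instability]\label{thm-small}\
\begin{enumerate}[$(i)$]
\item Assume \eqref{S}, and let $X$ be the plane or any strip. There are $\eps_0,C>0$ such that, if $u_0\in\E^\infty(X)$ and $\DD(u_0)\le\eps_0$, then
$$\sup_{t\in\R}\DD(u(t))\le C\,\DD(u_0).$$
\item Condition \eqref{S} holds for the hexagonal lattice, and for all lattices of covolume $\pi$ close to it.
\item If $a(k)<|b(k)|$ for some $k$ and $X=\C$, there are $c>0$ and data with $\|u_0-\Psi\|_{L^2}$ arbitrarily small such that $\sup_{t\ge0}\DD(u(t))\ge c$.
\end{enumerate}
\end{theorem}

In particular, the hexagonal lattice is not the only stable one. By \cite[Theorem 1.1]{GST}, item $(iii)$ applies to all rectangular lattices. To prove $(i)$, we write $u$ in coordinates attached to the deformed crystal. In these coordinates the energy density is quadratic in the strain, up to a divergence. The simplest model for such an argument is the use of modulus and phase for plane waves of the Schr\"odinger equation \cite{Zh}.

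In \textit{Section \ref{sec5}}, we remove the smallness assumption. This section, and no other, relies on the certificate of \cite{OAI} in the quantitative form given in \cite{Cheng}. We quote it as \eqref{cert} and do not reprove it.

\begin{theorem}[Stability of the Abrikosov lattice for large perturbations]\label{thm-large}
Let $\Lambda$ be hexagonal, and $X=\C$ or $X=\C/\gamma\Z$. For every $M>0$ there is $C(M)$ such that, if $u_0\in\E^\infty(X)$ and $\DD(u_0)\le M$, then
$$\sup_{t\in\R}\DD(u(t))\le C(M)\,\DD(u_0),\qquad\sup_{t\in\R}\|u(t)\|_{L^\infty}\le C(M).$$
\end{theorem}

Thus no $L^2$ perturbation, however large, can melt the crystal. At all times, $u(t)$ is locally close to a translate of the original lattice outside a set of bounded area.

Finally, in \textit{Section \ref{sec6}}, we show that the element of $\OO$ must be allowed to depend on the disc.

\begin{theorem}[Failure of uniform orbital stability]\label{thm-phase}
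Let $\Lambda$ be hexagonal, and $X$ the plane or any strip. There are $\eta_0>0$ and data with $\|u_0-\Psi\|_{L^2(X)}$ arbitrarily small such that $\sup_{t\ge0}\inf_{U\in\OO}\|u(t)-U\|_{L^\infty}\ge\eta_0$.
\end{theorem}

\subsection{Perspectives}
Our proofs use conservation laws and give no decay. Whether $\sup_z\delta(u(t);z)\to0$ for small localized perturbations, which would be the nonlinear counterpart of the dispersive estimate of \cite{GST}, remains open. Theorem \ref{thm-small} also leaves out the borderline lattices, for which $a\ge|b|$ but \eqref{S} fails.

\subsection*{Notation}
We set $\rho=|u|^2$, $\rho_0=|\Psi|^2$ and $e_k(z)=e^{k\ov z-\ov kz}$. The function $e_k$ is $\Lambda$-periodic if and only if $k\in\Lambda$. Integrals and norms are over $X$ unless specified, and $\|\cdot\|$ is the $L^2$ norm. Let $|z|_X$ be $|z|$ in the plane, and $\dist(z,\R\ell_0)$ on a strip. A \emph{cutoff} is a function $\chi_R=\chi(|z|_X/R)$, $R\ge1$, with $0\le\chi\le1$ smooth, compactly supported and equal to $1$ near $0$. Then $\nabla\chi_R$ is bounded in $L^2(X)$ and tends weakly to $0$. The operators $D,\Db$ and the form $A$ are recalled in Appendix \ref{appA}. Constants may depend on $\Lambda$ and $X$.

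\section{(LLL) for bounded data}\label{sec2}

\subsection{Global existence}
We localize the energy at a scale which depends on the solution, as is done for infinite lattice systems \cite{LLL77,DSS}.

\begin{proof}[Proof of Theorem \ref{thm-gwp}]
Since $|K(z,z')|=\pi^{-1}e^{-|z-z'|^2/2}$, \eqref{LLL} is an ordinary differential equation in $\E^\infty$. It suffices to bound $y(t)=\|u(t)\|_{L^\infty}^2$, say for $t\ge0$. Let $w(z)=e^{-|z-z_0|/R}$ with $R\ge1$, and $G=|u|^2u$. As $K$ is Hermitian,
$$\frac d{dt}\int_\C w|u|^4=4\Im\int_\C w\ov G\,\Pi G=2\Im\iint_{\C^2}\big(w(z)-w(z')\big)\ov{G(z)}K(z,z')G(z').$$
We have $|w(z)-w(z')|\le R^{-1}|z-z'|e^{|z-z'|}\sqrt{w(z)w(z')}$. By Young's inequality, the right-hand side is at most $CR^{-1}\int_\C w|u|^6\le CR^{-1}y(t)\int_\C w|u|^4$. With \eqref{cauchy}, this gives
$$|u(t,z_0)|^4\lesssim\int_\C w|u(t)|^4\lesssim R^2y(0)^2\exp\Big(\frac CR\int_0^ty\Big).$$
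For fixed $t$, choose $R=1+\int_0^ty$. Then $y(t)\lesssim y(0)(1+\int_0^ty)$, and Gronwall's lemma concludes.
\end{proof}

\subsection{The relative energy}
From now on we replace $u$ by $e^{i\beta t}u$, which does not change $\DD$. The equation and its energy density become
$$i\partial_tu=N(u):=\Pi(|u|^2u)-\beta u,\qquad e(u):=|u|^4-2\beta|u|^2+\beta.$$
Note that $N$ vanishes on $\OO$ and that $\langle e(\Psi)\rangle=0$.

\begin{lemma}\label{lem-cons}
Let $u_0\in\E^\infty(X)$ with $N(u_0)\in L^2$. For $v\in\E^2(X)$,
\begin{equation}\label{rel}
\lim_{R\to\infty}\int\chi_R\big(e(u_0+v)-e(u_0)\big)=4\Re\int\ov{N(u_0)}v+\int e_{\ge2}(v),
\end{equation}
where $e_{\ge2}(v)$ collects the terms of degree at least $2$ in $v$. The solution satisfies $u-u_0\in C^1(\R;\E^2(X))$, and $\int\chi_R\big(e(u(t))-e(u_0)\big)\to0$ for each $t$.
\end{lemma}

\begin{proof}
Let $G=(|u_0|^2-\beta)u_0$. The term linear in $v$ is $4\Re\int\ov{\Pi(\chi_RG)}v$. The commutator $\Pi(\chi_RG)-\chi_RN(u_0)$ is $O(1/R)$ in $L^\infty$ and $O(\|\nabla\chi_R\|)$ in $L^2$, so it tends weakly to $0$. This gives \eqref{rel}.

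The equation $i\partial_tv=N(u_0+v)$ is an ordinary differential equation in $\E^2(X)\subset L^\infty$. Its solution is global by Theorem \ref{thm-gwp} and Gronwall's lemma. The right-hand side of \eqref{rel} has gradient $4N(u_0+v)$, hence it is conserved.
\end{proof}

\section{Linearized analysis around a general lattice}\label{sec3}

\subsection{Bloch decomposition}
Let $\Psi_k=R_k\Psi$. By \eqref{weyl}, we have $R_\ell\Psi_k=\varsigma_\ell e_k(\ell)\Psi_k$ and $\Psi_{k+\ell}=\varsigma_\ell e^{-i\omega(k,\ell)}\Psi_k$. Moreover $\langle\Psi_k\ov{e_{k+\ell}\Psi}\rangle=e^{-|k+\ell|^2/2}\langle\Psi_k\ov{\Psi_{k+\ell}}\rangle$, so that
\begin{equation}\label{fourier}
\ov\Psi\Psi_k=\sum_{\ell\in\Lambda}\varsigma_\ell\,e^{i\omega(k,\ell)}e^{-|k+\ell|^2/2}e_{k+\ell}.
\end{equation}
By Parseval's formula, $a(k)=2\langle|\Psi\Psi_k|^2\rangle-\beta$ and $b(k)=\langle\ov\Psi^2\Psi_k\Psi_{-k}\rangle$. These functions are even, and $a$ and $|b|$ are periodic.

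Let $\widehat X$ be the group of those $k$ for which $e_k$ is a function on $X$. Let $\mathcal K$ be a set of representatives of $\widehat X/\Lambda$, contained in the Voronoi cell of $0$ and symmetric up to a null set. The function $\Psi_k$ spans the part of the lowest Landau level which has its quasi-periodicity. Bloch's theorem thus gives, for $v\in\E^2(X)$ and a suitable Haar measure $dk$,
$$v=\int_{\mathcal K}\hat v(k)\Psi_k\,dk,\qquad\|v\|^2=\int_{\mathcal K}|\hat v|^2dk.$$
Extend $\hat v$ so that $\hat v(k)\Psi_k$ is periodic in $k$, and let $\check v(k)=\ov{\hat v(-k)}$. By \eqref{fourier},
\begin{equation}\label{vhat}
\ov\Psi v=\int_{\widehat X}e^{-|k|^2/2}\hat v(k)e_k\,dk,\qquad\hat v(k+\ell)=\varsigma_\ell e^{i\omega(k,\ell)}\hat v(k).
\end{equation}
The quadratic part of \eqref{rel} at $u_0=\Psi$ is
\begin{equation}\label{Q}
\begin{aligned}
Q(v)&=\int(4\rho_0-2\beta)|v|^2+2\Re(\ov\Psi^2v^2)\\
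&=\int_{\mathcal K}2(a-|b|)|\hat v|^2+|b|\,|e^{i\arg b}\hat v+\check v|^2\,dk.
\end{aligned}
\end{equation}

\subsection{The Hessian}
The next lemma says that $Q$ controls the variation of the density, up to a slowly varying displacement.

\begin{lemma}\label{lem-lin}
Assume \eqref{S}. For every $v\in\E^2(X)$, there is $\alpha_1\in H^1(X;\R^2)$ such that
$$\|\nabla\alpha_1\|^2+\|2\Re(\ov\Psi v)-\alpha_1\cdot\nabla\rho_0\|^2\lesssim Q(v).$$
\end{lemma}

\begin{proof}
Let $v_\pm=\hat v\pm\check v$. Since $b$ is even and $b(0)=\beta$, we have $\arg b=O(|k|^2)$. Hence \eqref{Q} and \eqref{S} give $\int_{\mathcal K}|v_+|^2+|k|^4|v_-|^2\lesssim Q(v)$. By \eqref{vhat},
$$2\Re(\ov\Psi v)=\int_{\mathcal K}\sum_\ell\varsigma_\ell e^{-|k+\ell|^2/2}\big(v_+\cos\omega(k,\ell)+iv_-\sin\omega(k,\ell)\big)e_{k+\ell}\,dk.$$
Up to $O(Q(v)^{1/2})$ in $L^2$, the coefficient of $e_{k+\ell}$ may be replaced by $i\omega(k,\ell)\varsigma_\ell e^{-|\ell|^2/2}v_-$. Now $\rho_0=\sum\varsigma_\ell e^{-|\ell|^2/2}e_\ell$ and $k\cdot\nabla e_\ell=2i\omega(k,\ell)e_\ell$. We can therefore take $\alpha_1=\frac12\int_{\mathcal K}(\Re k,\Im k)\,v_-e_k\,dk$, which is real because $\ov{v_-(-k)}=-v_-(k)$.
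\end{proof}

\begin{prop}\label{prop-S}
Condition \eqref{S} is open among lattices of covolume $\pi$, and it holds for the hexagonal lattice.
\end{prop}

This is Theorem \ref{thm-small} $(ii)$. Positivity of the Hessian at the hexagonal lattice is not new (see \cite{Nier,Cheng}, and \cite{GST} for one line of quasi-momenta). We give a short proof of the proposition in Appendix \ref{appB}.

\section{Nonlinear analysis around a general lattice}\label{sec4}

\subsection{The local distance}
Let $\OO^*=\{U(\nu\,\cdot):U\in\OO,\ |\nu|=1\}$, and define $\delta_r^*$, $\delta^*$, $\DD^*$ by replacing $\OO$ with $\OO^*$.

\begin{lemma}\label{lem-dist}
Let $u\in\E^\infty(X)$.
\begin{enumerate}[$(i)$]
\item If $U\in\OO$ attains $\delta(u;z)$, then for all $z'\in\C$,
$$|u-U|(z')\lesssim(1+|z'-z|)^3\,\|\delta(u;\cdot)\|_{L^2(B(z,|z'-z|+2))}.$$
In particular $\|\delta_r(u;\cdot)\|_{L^2\cap L^\infty}\lesssim_r\DD(u)$. The same holds for $\OO^*$.
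\item We have $\|u\|_{L^\infty}\lesssim1+\DD(u)$ and $\|N(u)\|\lesssim(1+\|u\|_{L^\infty}^2)\DD(u)$.
\item If $\delta_2(u;z)$ is small, then $\delta(u;z)\lesssim\min_{\alpha\in\C}\|\rho-\rho_0(\cdot+\alpha)\|_{L^2(B(z,2))}$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ A Killing field which preserves $\rho_0$ vanishes on $\Lambda$, hence is zero. So the orbits $\OO$ and $\OO^*$ are compact manifolds, of dimensions $3$ and $4$. By analytic continuation, restriction to any disc embeds them in $L^2$ of that disc. The tangent vectors at $U$ are spanned by $iU$, by $\Gamma_hU:=\partial_sR_{sh}U|_{s=0}=hDU+2i\omega(z,h)U$ and, for $\OO^*$, by $i(zDU+|z|^2U)$. They grow at most quadratically. Using translation invariance, we get for $U,U'$ in the orbit
\begin{equation}\label{rigid}
|U-U'|(z')\lesssim(1+|z'-z|)^2\|U-U'\|_{L^2(B(z,1/2))}.
\end{equation}
Tile the plane by squares of side $1/4$. In each square, choose a point $z_n$ where $\delta(u;\cdot)^2$ is at most its average, and a minimizer $U_n$ at $z_n$. For adjacent squares, the discs $B(z_n,1)$ share a disc of radius $1/2$. Summing \eqref{rigid} along the squares which meet $[z,z']$, and using \eqref{cauchy} in the last one, gives the estimate for the $U_n$ of the first square, with radius $|z'-z|+1$. A last use of \eqref{rigid} replaces this $U_n$ by $U$.

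$(ii)$ The first bound follows from $(i)$. For the second, write $N(u)(z)=(N(u)-N(U))(z)$ and use $(i)$ and the Gaussian decay of $K$.

$(iii)$ Take $z=0$. Let $\kappa\lesssim\delta_2(u;0)$ be the minimum, attained at $|U|^2$ with $U\in\OO$. The restriction of $|U|$ to a disc determines $U$ up to a phase. By compactness, this phase can be chosen so that $u-U$ is uniformly small on $B(0,3/2)$. There is an annulus of fixed width in $\{1<|z|<3/2\}$ on which $|U|\gtrsim1$. There, $h=\log(u/U)$ is holomorphic and $\|\Re h\|_{L^2}\lesssim\kappa$. Hence $|h-i\theta|\lesssim\kappa$ on the middle circle, for some $\theta\in\R$. We conclude by the maximum principle for $(u-e^{i\theta}U)e^{|z|^2/2}$.
\end{proof}

\subsection{Coordinates attached to the crystal}
Given smooth maps $\vartheta:\C\to\R$ and $Y=\mathrm{id}+\alpha:\C\to\C$, we write $F^Y=e^{i\vartheta}F\circ Y$, and we define $Z=(p,q,g,f)$ by
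$$p=\partial\alpha,\qquad q=\db\alpha,\qquad\ov g\,dz+g\,d\ov z=d\vartheta+Y^*A-A,\qquad f=u-\Psi^Y.$$
We call $(\vartheta,Y)$ a \emph{chart} for $u$ if $Z$ is small in $L^2\cap L^\infty(X)$; then $Y$ is a diffeomorphism. On a strip we also require that $\alpha$ be periodic and that $\vartheta(z+\ell_0)=\vartheta(z)+\omega(\alpha(z),\ell_0)$ modulo $2\pi$. This makes $g$ periodic, and ensures that $F\mapsto F^Y$ preserves the boundary condition.

The chain rule reads
\begin{equation}\label{chain}
\begin{aligned}
D(F^Y)&=(1+p)(DF)^Y+\ov q(\Db F)^Y+i\ov gF^Y,\\
\Db(F^Y)&=(1+\ov p)(\Db F)^Y+q(DF)^Y+igF^Y.
\end{aligned}
\end{equation}
Since $\Db u=\Db\Psi=0$ and $dA$ is twice the area form, we have the constraints
\begin{equation}\label{constr}
\Db f=-q(D\Psi)^Y-ig\Psi^Y,\qquad2\Im\partial g=\det\nabla Y-1=2\Re p+|p|^2-|q|^2.
\end{equation}

\begin{lemma}\label{lem-chart}
If $\DD(u)$ is small, then $u$ has a chart with $|Z(z)|\lesssim\delta_2(u;z)$. For two such functions $u,u'$, we have $\dist(\alpha(z)-\alpha'(z),\Lambda)\lesssim\|u-u'\|_{L^2(B(z,1))}$.
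\end{lemma}

\begin{proof}
Let $P$ be the nearest point projection onto $\OO$ in $L^2(B(0,1))$. It is smooth near $\OO$ and commutes with phase rotations. Since $(\vartheta,Y)\mapsto e^{i\vartheta}R_Y\Psi$ is a covering of $\OO$, we can lift
$$U_z:=P(R_zu)=e^{i\vartheta(z)}R_{Y(z)}\Psi.$$
Then $f(z)=(R_zu-U_z)(0)=O(\delta(u;z))$. The last claim holds because $P$ is Lipschitz.

Fix $z$, and let $U$ attain $\delta_2(u;z)$. At $h=0$, the maps $h\mapsto P(R_hR_zu)$ and $h\mapsto P(R_hR_zU)=R_hR_zU$ agree up to $O(\delta_2)$, and so do their derivatives. By \eqref{weyl}, the first map is $e^{i\omega(h,z)}U_{z+h}$, and its derivative is
$$i(d\vartheta+Y^*A-A)(h)\,U_z+\Gamma_{dY(h)}U_z.$$
The derivative of the second is $\Gamma_hU_z+O(\delta_2)$. The vectors $iU_z,\Gamma_1U_z,\Gamma_iU_z$ are uniformly independent over $\R$, so $|\nabla\alpha|+|g|\lesssim\delta_2$.

On a strip, $U_{z+\ell_0}=\varsigma_{\ell_0}e^{-i\omega(z,\ell_0)}U_z$. Thus $\alpha(z+\ell_0)-\alpha(z)$ belongs to $\Lambda$; being small, it is zero. The condition on $\vartheta$ then follows from \eqref{weyl}.
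\end{proof}

\begin{remark}\label{rk-zeros}
By Rouch\'e's theorem, $u$ has one simple zero $z_\ell$ at distance $O(\delta(u;Y^{-1}(\ell)))$ from each point $Y^{-1}(\ell)$, $\ell\in\Lambda$. It has no other zero, since $|u|\ge|\Psi|\circ Y-|f|$. Hence $\sum_\ell|z_{\ell+\ell'}-z_\ell-\ell'|^2\lesssim_{\ell'}\DD(u)^2$ for each $\ell'\in\Lambda$, the sum being over the sites of $X$.
\end{remark}

\subsection{The energy in a chart}

\begin{lemma}\label{lem-dens}
There are $\sigma\in\C$, a smooth periodic function $\phi$ of mean zero, and a real quadratic form $\mathfrak q(y;\cdot)$ with bounded coefficients, depending only on $\Lambda$, such that in any chart
\begin{equation}\label{dens}
e(u)=\Re(\sigma q)+\Delta(\phi\circ Y)+\dv\mathcal J+\mathfrak q(Y;p,q,g,e^{-i\vartheta}f)+O(|Z|^3),
\end{equation}
where $\mathcal J=O(|Z|)$ is a vector field on $X$. If $\Lambda$ is hexagonal, then $\sigma=0$.
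\end{lemma}

\begin{proof}
\step{Periodic potentials.} Let $\bar e=e(\Psi)$. On a cell, $(\rho_0-\beta)\Psi$ is orthogonal to $\ker\Db=\C\Psi$. It is therefore equal to $-D\zeta$ for a unique smooth $\zeta$ with the quasi-periodicity of $\Psi$. By \eqref{comm},
$$\db(\ov\zeta\Psi)=(\beta-\rho_0)\rho_0,\qquad\db(\ov\zeta D\Psi)=-\tfrac12\partial\bar e-\ov\zeta\Psi.$$
The second identity shows that $\langle\ov\zeta\Psi\rangle=0$. The first then shows that $\ov\zeta\Psi=\partial\psi$, with $\psi$ real, periodic and of mean zero. Choose periodic $\tau$ and $\phi$ with $\db\tau=-2\bar e-4\psi$, $\Delta\phi=\bar e$ and $\langle\phi\rangle=0$. Then $\partial\tau-4\ov\zeta D\Psi$ is periodic and holomorphic, hence equal to a constant $\sigma$.

In the hexagonal case, $\Psi(jz)=j\Psi(z)$. It follows that $D\Psi(jz)=D\Psi(z)$ and $\zeta(jz)=j^2\zeta(z)$, so that $\sigma=-4\langle\ov\zeta D\Psi\rangle=0$.

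\step{Expansion.} Write $\simeq$ for equality modulo terms of the last three types in \eqref{dens}. Periodic functions are evaluated at $Y$. By \eqref{chain}, \eqref{comm} and \eqref{constr},
\begin{align*}
e(u)-\bar e&\simeq-4\Re\big(\ov{D(\zeta^Y)}f\big)\simeq4\Re\big(\ov{\zeta^Y}\,\Db f\big)\\
&=\Re\big(q(\sigma-\partial\tau)\big)-4\Re(ig\,\partial\psi).
\end{align*}
Next, $-4\Re(ig\,\partial\psi)\simeq-4\psi\Im\partial g\simeq-4\psi\Re p$ by \eqref{constr}. By Piola's identity,
$$\bar e\det\nabla Y=\dv\big(\mathrm{adj}(\nabla Y)(\nabla\phi)\circ Y\big)\simeq\Delta(\phi\circ Y),$$
so that $\bar e\simeq\Delta(\phi\circ Y)-2\bar e\Re p$. Adding up,
$$e(u)\simeq\Re(\sigma q)+\Delta(\phi\circ Y)+\Re(p\,\db\tau-q\,\partial\tau).$$
Since $\db p=\partial q$, we have $p\,\db\tau-q\,\partial\tau\simeq\db(p\,\tau\circ Y)-\partial(q\,\tau\circ Y)\simeq0$.
\end{proof}

As $\phi$ has mean zero, $\phi\circ Y$ is the divergence of a bounded field plus $O(|Z|)$. Thus $\int\chi_R\Delta(\phi\circ Y)=O(1/R)$. Also $\int\nabla\chi_R\cdot\mathcal J\to0$. Let
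$$\wt Z=(\wt p,\wt q,\wt g,\wt f)=(p,q,g,e^{-i\vartheta}f)\circ Y^{-1},\qquad\mathcal Q(\wt Z)=\int\mathfrak q(y;\wt Z(y))\,dy.$$
The form $\mathcal Q$ is continuous on $L^2$, and a change of variables gives
\begin{equation}\label{H}
\mathcal H:=\lim_{R\to\infty}\int\chi_R\big(e(u)-\Re(\sigma\db\alpha)\big)=\mathcal Q(\wt Z)+O(\|Z\|_{L^\infty}\|Z\|^2).
\end{equation}
We write $\mathcal H(u)$ when the chart is that of Lemma \ref{lem-chart}. There is no need to compute $\mathfrak q$, thanks to the following lemma.

\begin{lemma}\label{lem-ident}
Let $v\in\E^2(X)$, $\alpha'\in C_c^\infty(X;\C)$ and $\theta\in C_c^\infty(X;\R)$. Then $\mathcal Q(Z')=Q(v)$, where
$$Z'=\big(\partial\alpha',\ \db\alpha',\ \db\theta+i\alpha',\ v-\alpha'D\Psi-i\theta\Psi\big).$$
\end{lemma}

\begin{proof}
For small $s$, the maps $Y=\mathrm{id}+s\alpha'$ and $\vartheta=s(\theta+\omega(\alpha',z))$ form a chart for $\Psi+sv$, with $\wt Z=sZ'+O(s^2)$ in $L^2\cap L^\infty$. By \eqref{H}, $\mathcal H=s^2\mathcal Q(Z')+O(s^3)$. On the other hand, $\int\db\alpha'=0$ and $\int\chi_Re(\Psi)\to0$, so \eqref{rel} gives $\mathcal H=s^2Q(v)+O(s^3)$.
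\end{proof}

We record a consequence of \eqref{dens} for Sections \ref{sec5} and \ref{sec6}.

\begin{lemma}\label{lem-upper}
If $\Lambda$ is hexagonal and $\DD(u)\le M$, then $\sup_{R\ge1}|\int\chi_Re(u)|\le C(M)$.
\end{lemma}

\begin{proof}
For a small fixed $\eps_1$, the construction of Lemma \ref{lem-chart} works locally on $\Omega=\{\delta_2(u;\cdot)<\eps_1\}$. A change of lift translates $Y$ by an element of $\Lambda$ and leaves $Z$, $\Psi^Y$ and $\zeta^Y$ unchanged. So $\phi\circ Y$ and $\mathcal J$ are single-valued, and \eqref{dens} holds on $\Omega$ with $\sigma=0$.

Choose $0\le\eta\le1$ supported in $\Omega$, with bounded derivatives, and equal to $1$ at distance at least $1$ from $X\setminus\Omega$. Where $\eta\ne1$ we have $\delta_3\ge\eps_1$, so this set has measure $O(M^2)$. Test \eqref{dens} against $\eta\chi_R$ and integrate by parts as above. The terms where $\eta$ is differentiated, and $\int(1-\eta)\chi_Re(u)$, are integrals of bounded functions over this set. The other terms are $O(1+M^2)$.
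\end{proof}

\subsection{Coercivity and stability}

\begin{prop}\label{prop-coer}
Assume \eqref{S}. If $\DD(u)$ is small, then $\DD(u)^2\lesssim\mathcal H(u)\lesssim\DD(u)^2$.
\end{prop}

\begin{proof}
Let $\eps=\DD(u)$, which we may assume positive. The upper bound follows from \eqref{H}. Below, $O(\cdot)$ for functions refers to the $L^2$ norm.

\step{The constraints are almost linear.} Let $\wt\alpha=\alpha\circ Y^{-1}$, so that $Y^{-1}=\mathrm{id}-\wt\alpha$. Let $g_1$ be the coefficient of $d\ov z$ in $(Y^{-1})^*(\ov g\,dz+g\,d\ov z)$. Then
$$(\wt p,\wt q,\wt g)=(\partial\wt\alpha,\db\wt\alpha,g_1)+O(\eps^2),\qquad2\Im\partial g_1=1-\det\nabla Y^{-1}=2\Re\partial\wt\alpha+O(\eps^2).$$
By \eqref{constr} and \eqref{gap}, $Df$ and $\Db f$ are $O(\eps)$. Since $f=\wt f^{\,Y}$, \eqref{chain} shows that the same is true of $D\wt f$ and $\Db\wt f$, and then that
\begin{equation}\label{ft}
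\Db\wt f=-\wt qD\Psi-i\wt g\Psi+O(\eps^2).
\end{equation}

\step{Correction to a solution of the linear constraints.} Let $P_n$ be the Fourier projection on frequencies of modulus between $1/n$ and $n$. Choose $n$ so large that $P_n$ changes $\nabla\wt\alpha$ and $g_1$ by at most $\eps^2$. The functions $P_n\wt\alpha$ and $P_ng_1$ belong to $H^\infty(X)$. We can solve $\db(\theta+i\theta')=P_n(g_1-i\wt\alpha)$ with real $\theta,\theta'\in H^\infty$. Then $\partial\db\theta'=P_n(\Im\partial g_1-\Re\partial\wt\alpha)=O(\eps^2)$. Hence $\alpha'=P_n\wt\alpha+\db\theta'$ satisfies
$$\nabla\alpha'=\nabla\wt\alpha+O(\eps^2),\qquad\db\theta+i\alpha'=\wt g+O(\eps^2).$$
By density in $H^1$, we may keep these relations and take $\alpha',\theta\in C_c^\infty(X)$.

Let $v_1=\wt f+\alpha'D\Psi+i\theta\Psi$ and $v=\Pi v_1$. By \eqref{ft} and $\Db D\Psi=-\Psi$, we have $\Db v_1=O(\eps^2)$. So $v=v_1+O(\eps^2)$ by \eqref{gap}. In the notation of Lemma \ref{lem-ident}, $Z'=\wt Z+O(\eps^2)$, and therefore
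\begin{equation}\label{HQ}
\mathcal H(u)=Q(v)+O(\eps^3).
\end{equation}

\step{Return to $u$.} Let $\kappa=Q(v)^{1/2}+\eps^2$; by \eqref{HQ}, $\kappa\lesssim\eps$. Take $\alpha_1$ from Lemma \ref{lem-lin} and set $\eta=\alpha_1-\alpha'$, identifying $\R^2$ with $\C$. Since $\ov\Psi D\Psi=\partial\rho_0$,
$$2\Re(\ov\Psi\wt f)=\eta\cdot\nabla\rho_0+O(\kappa).$$
Thus $\nabla\eta$ and $\eta\cdot\nabla\rho_0$ are $O(\eps)$. The two partial derivatives of $\rho_0$ are linearly independent, so Poincar\'e's inequality on each cell gives $\|\eta\|_{L^4}\lesssim\|\eta\|_{H^1}\lesssim\eps$. By Taylor's formula,
$$\rho\circ Y^{-1}=|\Psi+\wt f|^2=\rho_0\circ(\mathrm{id}+\eta)+O(\kappa).$$
In other words, $\rho=\rho_0\circ(\mathrm{id}+\xi)+O(\kappa)$ with $\xi=(\wt\alpha-\alpha'+\alpha_1)\circ Y$, and $\nabla\xi=O(\kappa)$. On each disc $B(z,2)$, replace $\xi$ by its average, using Poincar\'e's inequality, and apply Lemma \ref{lem-dist} $(iii)$. Integrating in $z$ gives $\eps\lesssim\kappa$. For small $\eps$, this means $Q(v)\gtrsim\eps^2$, and \eqref{HQ} concludes.
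\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-small} $(i)$]
By Lemma \ref{lem-dist} $(ii)$, Lemma \ref{lem-cons} applies. In particular $\DD(u(t))$ is finite and continuous, because $|\DD(u)-\DD(u')|\le\sqrt\pi\|u-u'\|$. Consider an interval on which it is small. For $t'$ close to $t$, Lemma \ref{lem-chart} shows that $\dist(\alpha(t)-\alpha(t'),\Lambda)$ is uniformly small and belongs to $L^2$. Hence $\alpha(t)-\alpha(t')$ is a constant plus an $L^2$ function, and $\int\chi_R\db(\alpha(t)-\alpha(t'))\to0$. By Lemma \ref{lem-cons}, $\mathcal H(u(t))$ is then constant on the interval. Proposition \ref{prop-coer} gives $\DD(u(t))\le C\DD(u_0)$ as long as $\DD(u(t))$ is small, hence for all $t$ by continuity.
\end{proof}

\subsection{Instability}
\begin{proof}[Proof of Theorem \ref{thm-small} $(iii)$]
The zeros of $b$ are isolated, so $a/|b|$ is continuous on a connected set. It equals $1$ at $0$ and is smaller somewhere, so it takes a value in $(-1,1)$. Thus $\lambda^2:=\max(|b|^2-a^2)$ is positive; take $\lambda>0$.

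The linearization $\mathcal L$ of $-iN$ at $\Psi$ acts on $(\hat v,\check v)$ by the matrix $-i\left(\begin{smallmatrix}a&\ov b\\-b&-a\end{smallmatrix}\right)$. This matrix is traceless and its square is $|b|^2-a^2$. Hence $\|e^{t\mathcal L}\|\lesssim e^{\lambda t}$ for $t\ge0$. Concentrating eigenvectors near a maximum point and its opposite, we find unit vectors $w\in\E^2$ with $\mathcal Lw-\lambda w$ arbitrarily small.

Fix a small $c_0>0$. For $\eps<c_0$, define $t_1$ by $\eps e^{\lambda t_1}=c_0$, and choose $w$ with $\|\mathcal Le^{t_1\mathcal L}w\|\ge\lambda e^{\lambda t_1}/2$. The nonlinearity is quadratic in $\E^2$, so Duhamel's formula for $u_0=\Psi+\eps w$ gives $u(t)=\Psi+\eps e^{t\mathcal L}w+O(\eps^2e^{2\lambda t})$ on $[0,t_1]$. By Lemma \ref{lem-dist} $(ii)$, $\DD(u(t_1))\gtrsim\|N(u(t_1))\|\ge\lambda c_0/2-Cc_0^2$.
\end{proof}

\section{Large perturbations of the hexagonal lattice}\label{sec5}

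In this section $\Lambda=\gamma\Z[j]$. Let $\mathcal F\varphi(k)=\pi^{-1}\int_\C\varphi\,e_k$ be the symplectic Fourier transform, which is an involution. We use the following statement: \emph{there are a real radial Schwartz function $\varphi$ and $c>0$ such that}
\begin{equation}\label{cert}\tag{C}
\begin{gathered}
\varphi(\ell)=e^{-|\ell|^2}\quad\text{and}\quad\mathcal F\varphi(\ell)=0\qquad(\ell\in\Lambda\setminus\{0\}),\\
\min\big(e^{-|k|^2}-\varphi(k),\,\mathcal F\varphi(k)\big)\ge c\,e^{-|k|^2}\dist(|k|^2,\gamma^2\N^*)^2\qquad(k\in\C).
\end{gathered}
\end{equation}
The function $\varphi$ is constructed in \cite{OAI}. The lower bound is derived from the estimates of that paper in \cite[Proposition 4.3]{Cheng}, in a slightly stronger form and in the variable $k/\sqrt\pi$.

Let $T$ be the convolution operator defined by $Te_k=m(k)e_k$, where
$$m(k)=e^{-|k|^2}\,|k|^{-2}\sin(\pi|k|^2/\gamma^2).$$
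The symbol $m$ is a Schwartz function. It vanishes exactly on the circles $|k|^2\in\gamma^2\N^*$, to first order. In particular $T(|U|^2-1)=0$ for $U\in\OO^*$. We show in turn that the energy controls $T(\rho-1)$, that this controls $\DD^*$, and that $\DD^*$ controls $\DD$. Only the first step uses \eqref{cert}.

\subsection{A lower bound for the energy}
For $u=Fe^{-|z|^2/2}\in\E^\infty$, define the distribution $\mathcal A$ by $\rho=\int_\C e^{-|k|^2/2}\mathcal A(k)e_k\,dk$. Up to normalization, $\mathcal A$ is the ambiguity function of the tempered distribution whose Bargmann transform is $F$, so it is tempered \cite{Folland}. Let $\mathcal B(k',k)=\mathcal A(k'/2+k)\mathcal A(k'/2-k)$. The next lemma is a form of the classical self-duality of ambiguity functions; for $k'=0$, compare \cite{Haldane,Cheng}.

\begin{lemma}\label{lem-dual}
For all $\Phi\in\mathscr S(\C^2)$, we have $\langle\mathcal B,\Phi\rangle=\langle\mathcal B,\mathcal F\Phi\rangle$, where $\mathcal F$ acts on the variable $k$.
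\end{lemma}

\begin{proof}
By polarization, $F(z)\ov{F(w)}=e^{z\ov w}\langle\mathcal A,e^{-|k|^2/2+k\ov w-\ov kz}\rangle$. Therefore, for $x,y\in\C$,
$$F(z+x)F(z-x)\ov{F(w+y)F(w-y)}=e^{2z\ov w}\big\langle\mathcal B,\ e^{-|k'|^2/4+k'\ov w-\ov{k'}z}\,\Phi_{x,y}(k)\big\rangle,$$
where $\Phi_{x,y}(k)=e^{-|k|^2+2k\ov y-2\ov kx+2x\ov y}$. The left-hand side is even in $x$, and a Gaussian integration gives $\mathcal F\Phi_{x,y}=\Phi_{-x,y}$. These test functions span a dense subspace of $\mathscr S(\C^2)$.
\end{proof}

\begin{prop}\label{prop-T}
There are $c,C>0$ such that, whenever $\DD(u)<\infty$,
$$c\|T(\rho-1)\|^2\le C+\limsup_{R\to\infty}\int\chi_R^4\,e(u),\qquad\|u\|_{L^\infty}^2\le C\big(1+\|T(\rho-1)\|\big).$$
\end{prop}

\begin{proof}
\step{Finite mass.} This step is the linear programming argument of \cite{DS0,Cheng}. Let $W=1+e^{|k|^2}(\mathcal F\varphi-\varphi)$. By \eqref{cert}, $W\ge cm^2$. By Poisson summation, $\mathcal F\varphi(0)=\varphi(0)+\beta-1$, so $W(0)=\beta$. Choose an even Schwartz function $W_1$ with $cm^2\le W_1\le W$ and $W_1(0)=\beta$, and let $T_1$ be the corresponding multiplier.

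If $u\in\E^2(X)$, then by \eqref{weyl} $\mathcal A$ is a measure on $\widehat X$ with a bounded continuous density, proportional to $\int\ov uR_{-k}u$. Concentrating the test function at $k'=0$ in Lemma \ref{lem-dual} gives $\int_{\widehat X}(\mathcal F\varphi-\varphi)|\mathcal A|^2=0$. Hence, by Plancherel's formula,
\begin{equation}\label{LP}
\int\rho^2=\int_{\widehat X}W|\hat\rho|^2\ge\int\rho\,T_1\rho.
\end{equation}

\step{Truncation.} Now let $\DD(u)<\infty$ and $\rho_R=|\Pi(\chi_Ru)|^2$. Set $w_R=R^{-2}(1+|z|_X/R)^{-3}$. The kernel of $T_1$ is even, so $T_1\chi_R^2=\beta\chi_R^2+O(w_R)$. Applying \eqref{LP} to $\rho_R$, we get
\begin{align*}
c\|T(\rho_R-\chi_R^2)\|^2&\le\int(\rho_R-\chi_R^2)\,T_1(\rho_R-\chi_R^2)\\
&\le\int\big(\rho_R^2-2\beta\chi_R^2\rho_R+\beta\chi_R^4\big)+C\int w_R(1+\rho_R).
\end{align*}
By \eqref{taylor}, $\Pi(\chi_Ru)=\chi_Ru+\db\chi_R\,Du+O\big(w_R\,(e^{-|\cdot|}*|u|)\big)$. So the right-hand side equals
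$$\int\chi_R^4\,e(u)+\frac18\int\nabla\chi_R^4\cdot\nabla e(u)+O\Big(\int w_R(1+|u|^4)\Big).$$
After an integration by parts, the second term is absorbed in the third. Since $|u|\lesssim1+\delta(u;\cdot)$ and $\delta(u;\cdot)\in L^4$, the upper limit of the third term is bounded independently of $u$. Finally $T(\rho_R-\chi_R^2)\to T(\rho-1)$ pointwise, and Fatou's lemma gives the first inequality.

\step{The uniform bound.} Let $T_0$ be the convolution with a Schwartz function which is nonnegative, positive at $0$, and whose symbol is compactly supported in $\{|k|<\gamma\}$. Then $\rho\lesssim T_0\rho$ by \eqref{cauchy}. Moreover $T_0=T_0'T$, where $T_0'$ has a Schwartz kernel. This gives the second inequality.
\end{proof}

\subsection{Two Liouville theorems}
The equality case of the energy bound is analyzed on tori in \cite{Cheng}, also through the arithmetic of $\Z[j]$. Related rigidity statements, nonlinear and linearized, underlie \cite{DS1,DS2}. We give direct proofs of the versions that we need.

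\begin{lemma}\label{lem-liou}
If $u\in\E^\infty$ and $T(\rho-1)=0$, then $u\in\OO^*$.
\end{lemma}

\begin{proof}
The hypothesis gives $\sin(\pi|k|^2/\gamma^2)\mathcal A=0$, that is, $e^{i\sqrt3|k|^2}\mathcal A=\mathcal A$. In particular $|k|^2\in\gamma^2\Z$ on the support $\Sigma$ of $\mathcal A$. Furthermore $\mathcal B$ is invariant under multiplication by
$$\exp\big(i\sqrt3(|k'/2+k|^2-|k'/2-k|^2)\big)=e_{i\sqrt3k'}(k).$$
By Lemma \ref{lem-dual}, it is also invariant under $(k',k)\mapsto(k',k+i\sqrt3k')$. Taking supports,
$$k_1\pm i\sqrt3(k_1+k_2)\in\Sigma\qquad\text{for all }k_1,k_2\in\Sigma.$$
Write $\ov{k_1}k_2=\gamma^2(x+iy)$ with $x,y$ real. The squared moduli of these two points belong to $\gamma^2\Z$, so $6x\pm2\sqrt3y\in\Z$. Since $6(x+iy)=(6x+2\sqrt3y)+4\sqrt3y\,j$, we obtain
\begin{equation}\label{eis}
6\,\ov{k_1}k_2\in\gamma^2\Z[j].
\end{equation}

As $m(0)\ne0$, $u$ is not zero. The distribution $\Delta\log\rho+4$ is $4\pi$ times the counting measure of its zeros. So $\rho$ is not constant, and $\Sigma\not\subset\{0\}$. By \eqref{eis}, the $\Z[j]$-module generated by $\Sigma$ is discrete. It is thus of the form $k_0\Z[j]$, and \eqref{eis} extends to it. Hence $n=|k_0|^2/\gamma^2$ belongs to $\frac16\N^*$.

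For $k_0\xi\in\Sigma$, we have $n|\xi|^2\in\Z$. If the denominator of $n$ were divisible by $2$ (respectively $3$), every such $\xi$ would be divisible in $\Z[j]$ by the prime $2$ (respectively $i\sqrt3$). This is impossible, since these $\xi$ generate $\Z[j]$. So $n$ is an integer.

Being bounded with spectrum in $k_0\Z[j]$, the function $\rho$ is periodic with respect to the dual lattice, which is hexagonal with covolume $\pi/n$. Integrating $\Delta\log\rho$ over a cell shows that $u$ has $1/n$ zeros there. Thus $n=1$, and $u$ has the same zeros as some $U\in\OO^*$. The entire function $u/U$ has periodic modulus, so it is constant. Finally $\langle\rho\rangle=1$, because $m(0)\neq0$.
\end{proof}

\begin{lemma}\label{lem-liou2}
Let $U\in\OO^*$, and let $v$ be a function of polynomial growth in the lowest Landau level. If $T\Re(\ov Uv)=0$, then $v$ is tangent to $\OO^*$ at $U$.
\end{lemma}

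\begin{proof}
We may take $U=\Psi$. Tangent vectors are solutions, so it suffices to show that the solutions form a real space of dimension at most $4$. Define the distribution $\hat v$ on $\C$ by the first formula in \eqref{vhat}. The second formula still holds, by approximating $v$ by $\Pi(\chi_Rv)$ in the plane. The equation $m(\hat v+\check v)=0$, translated by $\ell\in\Lambda$, reads
\begin{equation}\label{lin-eq}
m(k+\ell)\big(e^{2i\omega(k,\ell)}\hat v(k)+\check v(k)\big)=0.
\end{equation}
Let $k\notin\Lambda$. The three vertices $\ell$ of a lattice triangle containing $-k$ satisfy $|k+\ell|<\gamma$, and the three numbers $e^{2i\omega(k,\ell)}$ are not all equal. So $\hat v$ vanishes near $k$. Hence $v$ is determined by the restriction of $\hat v$ to a neighborhood of $0$.

There, $\ell=0$ gives $\check v=-\hat v$. For $|\ell|=\gamma$, \eqref{lin-eq} then becomes $(|k|^2+2\Re(\ov k\ell))\Im(\ov k\ell)\,\hat v=0$. Adding the equations for $\pm\ell$ gives $\Im(\ov k^2\ell^2)\hat v=0$, whence $k^2\hat v=\ov k^2\hat v=0$. So $\hat v$ is a combination of the Dirac mass and its derivatives $\partial$, $\db$, $\partial\db$. The condition $\check v=-\hat v$ leaves four real parameters.
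\end{proof}

\begin{prop}\label{prop-star}
If $\|u\|_{L^\infty}\le M$ and $\DD^*(u)<\infty$, then $\DD^*(u)\le C(M)\|T(\rho-1)\|$.
\end{prop}

\begin{proof}
Let $w=c(1+|z|)^{-3}$, normalized by $\int_\C w=1/2$. We claim that for some $C=C(M)$ and all $u\in\E^\infty$ bounded by $M$,
$$\delta^*(u;0)^2\le\int_\C w\,\big(C|T(\rho-1)|^2+\delta^*(u;\cdot)^2\big).$$
Applying this to $R_zu$ and integrating over $z\in X$ proves the proposition.

Suppose that $u_n$ violates the claim with $C=n$. Let $\eps_n=\delta^*(u_n;0)>0$, attained at $U_n$. By Montel's theorem and Lemma \ref{lem-liou}, a subsequence converges locally uniformly to some $U\in\OO^*$. So $\eps_n\to0$ and $U_n\to U$. Since $\int_\C w\,\delta^*(u_n;\cdot)^2\le\eps_n^2$, Lemma \ref{lem-dist} $(i)$ shows that $v_n=(u_n-U_n)/\eps_n$ is bounded by $C(1+|z|)^5$.

A subsequence of $v_n$ converges locally uniformly to some $v$. In $L^2(B(0,1))$, $v$ is a unit vector orthogonal to the tangent space of $\OO^*$ at $U$. On the other hand, $2T\Re(\ov Uv)=\lim\eps_n^{-1}T(|u_n|^2-1)=0$. This contradicts Lemma \ref{lem-liou2}.
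\end{proof}

\subsection{Control of the orientation}
The crystal may now contain defects. The next estimate plays the role of geometric rigidity \cite{FJM} in the presence of dislocations \cite{MSZ}.

\begin{prop}\label{prop-orient}
Let $X=\C$ or $X=\C/\gamma\Z$. If $\DD(u)<\infty$, then $\DD(u)\lesssim\DD^*(u)+\DD^*(u)^3$.
\end{prop}

\begin{proof}
An element of $\OO^*$ has the form $e^{i\vartheta}(R_Y\Psi)(\nu\,\cdot)$. Its distance to $\OO$ on a unit disc is comparable to $|\nu^6-1|$. We abbreviate $\DD^*=\DD^*(u)$.

\step{The strip.} Let $U$ attain $\delta_3^*(u;z)$. As $|u|$ has period $\gamma<2$, the functions $|U|$ and $|U(\cdot+\gamma)|$ differ by $O(\delta_3^*)$ in $L^2(B(z,1))$. Hence $|\nu^6-1|\lesssim\dist(\nu\gamma,\Lambda)\lesssim\delta_3^*$, and $\delta\lesssim\delta_3^*$.

\step{The plane: an equation for the orientation.} On $\Omega=\{\delta_2^*<\eps_1\}$, with $\eps_1$ small, project $R_zu$ onto $\OO^*$ as in Lemma \ref{lem-chart}. This defines $(\nu,Y)$ locally, up to a common multiplication by a sixth root of unity and a translation of $Y$. The operator $R_h$ acts on these coordinates by $(\nu,Y)\mapsto(\nu,Y+\nu h)$. The proof of that lemma thus gives
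$$|\nabla\nu|+|\partial Y-\nu|+|\db Y|\lesssim\delta_2^*.$$
The functions $G_1=6\nu^5\partial Y-5\nu^6$ and $G_2=6\nu^5\db Y$ are single-valued on $\Omega$. They satisfy $G_1=\nu^6+O(\delta_2^*)$, $G_2=O(\delta_2^*)$ and
$$\db G_1-\partial G_2=30\nu^4\big(\db\nu\,(\partial Y-\nu)-\partial\nu\,\db Y\big).$$
Multiply $G_1$ and $G_2$ by a function $\eta$ chosen as in Lemma \ref{lem-upper}, and keep the same names. With $\kappa=\min(1,\delta_3^*)$, we obtain on all of $\C$
$$\db G_1=\partial G_2+H,\qquad|H|\lesssim\kappa^2,\qquad|G_2|+\big||G_1|^2-1\big|\lesssim\kappa.$$
We also have $\delta\lesssim\delta_3^*+|G_1-1|$ and $|G_1-1|\lesssim\delta_3$. In particular $G_1-1\in L^2$, and it remains to bound its norm.

\step{The plane: the estimate.} Let $\mathcal S=\partial\db^{-1}$ be the Beurling transform, and $h=G_1-1-\mathcal SG_2$. Then $h\in L^2$ and $\db h=H$. By the Hardy--Littlewood--Sobolev inequality, $\|h\|_{L^4}^2\lesssim\|H\|_{L^{4/3}}^2\lesssim(\DD^*)^3$. Also $\|\mathcal SG_2\|+\|\mathcal SG_2\|_{L^4}^2\lesssim\DD^*$. From $2\Re(G_1-1)=|G_1|^2-1-|G_1-1|^2$, we deduce
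$$\|\Re h\|\lesssim\DD^*+(\DD^*)^3.$$
Next, $\int h^2$ is a constant times the absolutely convergent integral $\int_\C\widehat H(\xi)\widehat H(-\xi)\xi^{-2}d\xi$. The truncations of the Calder\'on--Zygmund kernel $\xi^{-2}$ to annuli have uniformly bounded Fourier transforms. Therefore $|\int h^2|\lesssim\|H\|_{L^1}^2\lesssim(\DD^*)^4$. We conclude with the identity $\|h\|^2=2\|\Re h\|^2-\Re\int h^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-large}]
By Lemma \ref{lem-cons}, $\DD(u(t))$ is finite for all $t$. Since $\chi_R^4$ is a cutoff, Lemmas \ref{lem-cons} and \ref{lem-upper} give $\limsup_R\int\chi_R^4e(u(t))\le C(M)$. By Proposition \ref{prop-T}, $\|T(\rho(t)-1)\|$ and $\|u(t)\|_{L^\infty}$ are at most $C(M)$. By Propositions \ref{prop-star} and \ref{prop-orient}, so is $\DD(u(t))$. This proves the theorem if $\DD(u_0)\ge\eps_0$. Otherwise, Theorem \ref{thm-small} applies.
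\end{proof}

\section{Growth of the phase}\label{sec6}

A small excess of mass spread over a large region stays there for a long time, and makes the phase turn faster in that region.

\begin{proof}[Proof of Theorem \ref{thm-phase}]
Let $V=R^2$ in the plane and $V=R$ on a strip. Fix a small $\eps$, let $R$ be large, and take $u_0=\Psi+\eps V^{-1/2}\Pi(\chi_R\Psi)$. Then $\|u_0-\Psi\|\lesssim\eps$. By Theorem \ref{thm-small}, $\DD(u(t))+\|N(u(t))\|\lesssim\eps$ for all $t$. Set
$$\mathcal M(t)=\int\chi_R(\rho-1),\qquad I(t)=\Im\int\chi_R\ov\Psi u,\qquad J(t)=\int\chi_Ru\,\ov{N(u)}.$$
We have $\mathcal M(0)\gtrsim\eps V^{1/2}$, $\mathcal M'=-2\Im J$ and $|I|\lesssim V$. By \eqref{taylor} and $2\rho\ov uDu=\partial(\rho^2)$,
$$J=\int\chi_Re(u)+\beta\mathcal M+\frac12\int\big(\partial\db\chi_R\,\rho^2+\db^2\chi_R\,\rho\ov uD^2u\big)+O(VR^{-3}).$$
At a cost $O(VR^{-3})$, we may replace $\rho^2$ and $\rho\ov uD^2u$ by their averages over the Voronoi cell centered at $z$. These averages are constants up to $O(\delta_2(u;z))$. So the last two terms are $O(V^{1/2}R^{-2})$.

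It follows that $\mathcal M(t)\gtrsim\eps V^{1/2}$ for $0\le t\le t_1=c\eps R^2$. By Lemma \ref{lem-upper}, $\Re J\gtrsim\eps V^{1/2}$ on this interval if $R$ is large. Suppose that $\|u(t)-\Psi\|_{L^\infty}\le2\eta_0$ on it, where $\eta_0$ is small and independent of $\eps$ and $R$. Then
$$I'=-\Re\int\chi_R\ov\Psi N(u)=-\Re J+O(\eta_0\eps V^{1/2})\le-c\eps V^{1/2}.$$
This gives $\eps^2R^2V^{1/2}\lesssim V$, which is false for large $R$. So $\|u(t)-\Psi\|_{L^\infty}>2\eta_0$ for some $t\geq0$.

Finally, let $U=e^{i\theta}R_\alpha\Psi$. We have $|U-\Psi|(z+\ell)=|e_\alpha(\ell)U-\Psi|(z)$, and $e_\alpha(\ell)\to1$ along some sequence of $\ell\in\Lambda$ with $|\ell|_X\to\infty$. Since $u(t)-\Psi$ vanishes at infinity, $\|U-\Psi\|_{L^\infty}\le\|u(t)-U\|_{L^\infty}$. Hence $\|u(t)-U\|_{L^\infty}>\eta_0$.
\end{proof}

\appendix
\section{Useful formulas}\label{appA}
For $u$ of polynomial growth in the lowest Landau level,
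\begin{equation}\label{weyl}
R_zR_\alpha=e^{i\omega(z,\alpha)}R_{z+\alpha},\qquad\Pi(e_ku)=e^{-|k|^2/2}R_ku.
\end{equation}
Let $D=\partial-\ov z/2$, $\Db=\db+z/2$ and $A=\Im(\ov z\,dz)$, so that $(d-iA)F=DF\,dz+\Db F\,d\ov z$. These operators commute with the $R_\alpha$, and the lowest Landau level is $\ker\Db$. We have
\begin{equation}\label{comm}
D\Db-\Db D=1,\qquad\db(\ov GF)=\ov{DG}\,F+\ov G\,\Db F.
\end{equation}
Consequently, if $F$ and $\Db F$ belong to $L^2(X)$,
\begin{equation}\label{gap}
\|DF\|^2=\|\Db F\|^2+\|F\|^2,\qquad\|F-\Pi F\|\le\|\Db F\|.
\end{equation}
If $\Db u=0$, Cauchy's estimates applied to $R_zu$ give
\begin{equation}\label{cauchy}
|D^nu(z)|\lesssim_{n,r}\|u\|_{L^2(B(z,r))}.
\end{equation}
Differentiating \eqref{weyl} in $k$, we find that for polynomials $\chi$ of degree at most $2$,
\begin{equation}\label{taylor}
\Pi(\chi u)=\chi u+\db\chi\,Du+\partial\db\chi\,u+\tfrac12\db^2\chi\,D^2u.
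\end{equation}
For a cutoff, we apply this at each point to its Taylor polynomial at that point.

\section{Proof of Proposition \ref{prop-S}}\label{appB}
Let $s=|k|^2$ and $S_n=\sum_\ell|\ell|^ne^{-|\ell|^2}$. Differentiating the Poisson formula $\sum e^{-t|\ell|^2}=t^{-1}\sum e^{-|\ell|^2/t}$ at $t=1$ gives $2S_2=\beta$. By \eqref{ab},
$$e^sa=2\sum_\ell e^{-|\ell|^2}\cosh(2\Re k\ov\ell)-\beta e^s,\qquad e^sb=\sum_\ell e^{-|\ell|^2}\cosh(2k\ov\ell).$$

\step{Openness.} For every lattice, both $e^sa$ and $e^s|b|$ are equal to $\beta+2\Re\sum_\ell e^{-|\ell|^2}k^2\ov\ell^2+O(|k|^4)$. So $a-|b|$ always vanishes to fourth order at $0$. Near $k=0$ it is smooth in $(\Lambda,k)$, and it is continuous everywhere. Hence \eqref{S} is an open condition.

\step{The hexagonal lattice.} We may take $k$ in the Voronoi cell, so that $s\le\gamma^2/3<1.21$. The first shells are $|\ell|^2/\gamma^2=1,3,4,7$, with $6,6,6,12$ points. On the first three, $\ell^6/\gamma^6=1,-27,64$. With $e^{-\gamma^2}=0.026579\ldots$, we find
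$$\beta=1.1595\ldots,\quad S_4=2.112\ldots,\quad S_6=7.767\ldots,\quad S_8=29.3\ldots,$$
$$S_{12}<580,\qquad S_{18}<3.5\cdot10^5,\qquad c_6:=\frac{2^6}{6!}\sum_\ell\ov\ell^6e^{-|\ell|^2}=0.6646\ldots$$
We also have $S_{2n}\le2^nn!\sum e^{-|\ell|^2/2}\le2.1\cdot2^nn!$.

The averages of $\cos^2$ and $\cos^4$ over six equally spaced angles are $\frac12$ and $\frac38$. Those of $\cos^6$ and $\cos^8$ are at least $\frac9{32}$ and $\frac{27}{128}$. Dropping the higher terms of $\cosh$, and using $e^s\le1+s+s^2/2+s^3/6+0.055s^4$, we get
\begin{align*}
e^sa&\ge\beta+\frac{S_4-\beta}2s^2+\Big(\frac{S_6}{20}-\frac\beta6\Big)s^3+\Big(\frac{3S_8}{1120}-0.055\beta\Big)s^4\\
&\ge\beta+0.475s^2+0.194s^3+0.013s^4.
\end{align*}
By symmetry, $e^sb$ is a power series in $k^6$, and
$$|e^sb-\beta-c_6k^6|\le\sum_{n\ge2}\frac{2^{6n}S_{6n}}{(6n)!}s^{3n}\le0.006s^6\le0.009s^4.$$
Therefore
$$e^s(a-|b|)\ge0.475s^2+0.194s^3-\big(|\beta+c_6k^6|-\beta\big).$$
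If $s\le1$, the last bracket is at most $0.665s^3$, and the right-hand side is at least $0.004s^2$. If $s>1$, let $\theta\in[0,\pi/6]$ be the angle between $k$ and the closest vector of the first shell. Then $\cos^2\theta\le\gamma^2/(4s)<\cos^2(\pi/12)$, so $\Re k^6\le0$. The bracket is now at most $c_6^2s^6/(2\beta)\le0.42s^2$. In both cases, \eqref{S} follows.\qed

\end{document}
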